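# The KdV approximation for water waves over a rough periodic bottom

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that long two-dimensional gravity waves over an arbitrary periodic Lipschitz bottom split into two counter-propagating Korteweg–de Vries waves, on the full KdV time scale, for well-prepared data. The height and period of the bottom are comparable to the depth, and steps and overhangs are allowed. This justifies, for the nonlinear free-surface Euler equations, the limit derived formally by Rosales and Papanicolaou in 1983.

## 1. Introduction

### 1.1 The problem and previous results

Consider water waves of amplitude $\varepsilon^2$ and length $\varepsilon^{-1}$, over times of order $\varepsilon^{-3}$. For a flat bottom, the KdV approximation was justified by Craig [9], Schneider and Wayne [20], and Bona, Colin and Lannes [5]. Iguchi [14] and Chazel [8] treated bottoms of height $O(\varepsilon^2)$ varying on the scale $\varepsilon^{-1}$. Israwi [15] treated other slowly varying bottoms.

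For a periodic bottom whose height and period are of order one, effective KdV equations were derived formally by Rosales and Papanicolaou [19] and by Craig, Guyenne, Nicholls and Sulem [10]. The absence of a justification is noted in [7] and by Bauer, Düll and Schneider [4]. The closest rigorous results that I know are the following.

- Approximation theorems for periodic *model* equations [3, 4].
- *Consistency* results for shallow-water homogenization, by Craig, Lannes and Sulem [11] and by Gloria and Lee [13].
- The large-time existence theorem of Fradin and Melinand [12]. To my knowledge, it does not cover bottoms that oscillate on the scale of the depth.
- Paulsen's shallow-water limit for *linear* waves over a step [17].

We prove the approximation theorem for the full nonlinear equations.

### 1.2 The equations

Let $(x_1,x_2)$ be the physical coordinates. The bottom is a simple Lipschitz curve in $\{x_2<0\}$, invariant under horizontal translation by $\ell$. It need not be a graph.

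Modulo this translation, the fluid domain at rest is an annulus. It is therefore the image of a strip $\{-h_*<\operatorname{Im}z<0\}$ under a conformal map $F$ with $F(\mathbb R)=\mathbb R$ and $F(z+\ell)=F(z)+\ell$. Choose units in which gravity and the effective depth $h_*$ equal $1$. By reflection, $F$ is conformal on $|\operatorname{Im}z|<1$. Thus
$$M=F'|_{\mathbb R}$$
is positive, real-analytic and $\ell$-periodic. A bar denotes the mean over a period, so $\overline M=1$.

Write $z=x+iy$, and let the free surface be $x\mapsto F(x+i\eta(t,x))$. Let $\psi(t,x)$ be the velocity potential on it, and put $U=(\eta,\psi)$. Let $G(\eta)$ be the Dirichlet–Neumann operator of the flat-bottomed domain $\{-1<y<\eta\}$. Set
$$\mathcal G=G(\eta)\psi,\qquad B=\frac{\mathcal G+\eta_x\psi_x}{1+\eta_x^2},\qquad V=\psi_x-B\eta_x,$$
$$N=\tfrac12\psi_x^2-\tfrac12(1+\eta_x^2)B^2,\qquad J=|F'(x+i\eta)|^2,\qquad Y=\operatorname{Im}F(x+i\eta).$$

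The variational problem for the potential $\phi$ is conformally invariant. In the variable $z$, surface particles move with velocity $J^{-1}\nabla\phi=J^{-1}(V,B)$, and Bernoulli's law reads $\phi_t+|\nabla\phi|^2/(2J)+Y=0$. Hence the gravity water wave equations are
$$U_t=\mathcal F(U):=\big(J^{-1}\mathcal G,\ -Y-J^{-1}N\big).\tag{1}$$

Write $\partial=\partial_x=iD$. We regard $\psi$ modulo constants and put
$$U^\flat=(\eta,\langle D\rangle^{-1}\psi_x),\qquad \|U\|_k=\|U^\flat\|_{H^k}.$$
The corresponding space is $Z^k$. An unlabelled norm, and the product $(\cdot,\cdot)$, are those of $L^2(\mathbb R)$. We also write
$$G_0=g(D)=\mathcal T\partial,\qquad g(\xi)=\xi\tanh\xi,\qquad \mathcal T=-i\tanh D.$$

### 1.3 The result

Let $\chi$ be the periodic, mean-zero solution of $G_0\chi=M-1$. Define
$$\sigma=\tfrac13+\overline{M\chi}\ \ge\tfrac13,\qquad b=\overline{M^{-1}}\ \ge1 .$$
Given $p_0,v_0\in H^\infty(\mathbb R)$, let $A_\pm(T,\cdot)$ be the global $H^\infty$ solutions [6] of
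$$\partial_TA_\pm\pm\tfrac12\big(\sigma A_\pm'''+3bA_\pm A_\pm'\big)=0,\qquad A_\pm(0)=\tfrac12(p_0\pm v_0).\tag{2}$$
Put $A^\varepsilon_\pm(t,x)=A_\pm(\varepsilon^3t,\varepsilon(x\mp t))$.

**Theorem.** Let $s\ge40$ be even, and let $T_0,C_0>0$ be arbitrary. There are $\varepsilon_0,C>0$ such that the following holds for $0<\varepsilon<\varepsilon_0$. Suppose that
$$\big\|\eta_0-\varepsilon^2M^{-1}p_0(\varepsilon x)\big\|_{H^{s+1}}+\big\|\partial\psi_0-\varepsilon^2v_0(\varepsilon x)+\varepsilon^3\chi'(x)v_0'(\varepsilon x)\big\|_{H^s}\le C_0\varepsilon^{7/2}.\tag{3}$$
Then (1) has a unique solution $U\in C([0,T_0\varepsilon^{-3}];Z^{s-1})$ with data $(\eta_0,\psi_0)$. On this whole interval,
$$\big\|\eta-\varepsilon^2M^{-1}(A_+^\varepsilon+A_-^\varepsilon)\big\|_{H^s}+\big\|\psi_x-\varepsilon^2(A^\varepsilon_+-A^\varepsilon_-)\big\|_{H^{s-1}}\le C\varepsilon^{5/2}.$$
The physical free surface is a graph $x_2=\zeta(t,x_1)$, and
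$$\sup_{x_1}\big|\zeta(t,x_1)-\varepsilon^2(A^\varepsilon_++A^\varepsilon_-)(t,x_1)\big|\le C\varepsilon^3 .$$

No smallness, smoothness or symmetry of the bottom is required. There is no non-resonance condition, and no spatial weight on the data. The data are *well prepared*: (3) prescribes the first periodic corrector. I make no claim for unprepared data. For a flat bottom, $M=1$, $\chi=0$, and (2) is the classical pair of KdV equations.

### 1.4 Method

We start from the idea of Paulsen [17], which builds on work of Hamilton, Nachbin, Cathala, and Lannes and Ming: flatten the rough bottom conformally, and measure regularity with powers of the Dirichlet–Neumann operator of the fluid at rest. Here that operator is $M^{-1}G_0$. Unlike $\partial$, it commutes with the linear flow.

A nonlinear obstacle remains. The solution oscillates on the scale of the bottom, so its $x$-derivatives have size $\varepsilon^2$ rather than $\varepsilon^3$. Standard energy estimates then stop at time $\varepsilon^{-2}$. We combine two energies.

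- The first is the Hessian of the Hamiltonian, in the spirit of [4]. It changes at the rate $\varepsilon^3$, but for water waves its estimate loses derivatives.
- The second is a high-order energy with a ghost weight in the sense of Alinhac [2]. Long waves outrun short waves, and the weight turns this fact into a damping term located on the long waves. This term absorbs the loss.

## 2. Preliminaries

Analytic maps are always defined on a small ball about $0$.

**Lemma 1.** For $k\ge1$ we have $G(\eta)\psi=G_0\psi+S(\eta)\psi_x$, where $S(\eta)$ is an integral operator with $S(0)=0$. Its kernel depends analytically on $\eta\in H^{k+2}$, with values in $H^k(\mathbb R^2)$.

*Proof.* By density, take $\eta,\psi_x\in H^\infty$. The holomorphic function $\phi_x-i\phi_y$ extends by reflection to the region between $z(x)=x+i\eta(x)$ and $z^r(x)=x-i\eta(x)-2i$. Put $\Pi=(V-iB)z'=\psi_x-i\mathcal G$, with conjugate $\Pi^*$. Plemelj's formula gives
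$$\pi i\,\Pi(x)=\mathrm{p.v.}\!\int\frac{z'(x)\Pi(x')}{z(x)-z(x')}dx'-\int\frac{z'(x)\Pi^*(x')}{z(x)-z^r(x')}dx'.$$
The two kernels are $(x-x')^{-1}+K_1$ and $(x-x'+2i)^{-1}+K_2$, where
$$K_j=\partial_x\log(1+iQ_j),\qquad Q_1=\frac{\eta(x)-\eta(x')}{x-x'},\qquad Q_2=\frac{\eta(x)+\eta(x')}{x-x'+2i}.$$
We have $\|Q_j\|_{H^{k+1}(\mathbb R^2)}\lesssim\|\eta\|_{H^{k+2}}$. For $Q_1$, this follows from $|\widehat Q_1(\xi,\xi')|=2\pi|\hat\eta(\xi+\xi')|1_{\xi\xi'>0}$. Since $H^{k+1}(\mathbb R^2)$ is an algebra, $K_j\in H^k(\mathbb R^2)$ is analytic in $\eta$.

Taking real parts gives
$$\pi(1+e^{-2|D|})(\mathcal G-G_0\psi)=\operatorname{Re}(K_1\Pi-K_2\Pi^*).$$
Kernels in $H^k(\mathbb R^2)$ form a Banach algebra under composition, stable under bounded Fourier multipliers. We can therefore solve for $\mathcal G$ by a Neumann series. ∎

In particular, $\mathcal G:Z^{k+2}\to H^k$ and $\mathcal F:Z^{k+2}\to Z^k$ are analytic.

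We use the shape derivative formula [16, Theorem 3.21]:
$$D\mathcal G(U)[f]=G(\eta)(f_2-Bf_1)-\partial(Vf_1).\tag{4}$$
With Lemma 1, it shows that
$$U\mapsto D\mathcal G(U)\ \text{ is analytic from }Z^8\text{ to }\mathcal L(Z^{j+1},H^j),\qquad j=0,1.\tag{5}$$
Taking $f=(\eta,0)$ in (4) determines the Taylor terms $G_j(\eta)$ recursively. In particular,
$$\begin{aligned}G_1(\eta)\psi&=-\partial(\eta\psi_x)-G_0(\eta G_0\psi),\\ 2G_2(\eta)\psi&=-G_1(\eta)(\eta G_0\psi)+G_0\big(\eta^2\psi_{xx}+\eta G_0(\eta G_0\psi)\big)+\partial(\eta\eta_xG_0\psi).\end{aligned}\tag{6}$$
By induction, every Taylor term of $\mathcal G$ or $\mathcal F$ is built from $\eta$, $\psi_x$ and smooth periodic functions, using products, $\partial$ and $\mathcal T$. Since $F$ is real on $\mathbb R$,
$$J=M^2+O(\eta^2),\qquad Y=M\eta+O(\eta^3).\tag{7}$$

Let $\Psi^k$ denote the classical pseudodifferential operators of integer order $k$, with symbol estimates uniform in $x$. Call a weight $\nu>0$ *admissible* if
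$$|\partial^j\nu|\le C_j\nu\quad(j\ge0),\qquad \nu(x)\le C\langle x-x'\rangle^{n}\nu(x').$$
For families of weights, the constants must be uniform. Products and real powers of admissible weights are admissible.

**Lemma 2.** Fix $L\in\Psi^k$, and let $\nu$ range over an admissible family. Then $\nu L\nu^{-1}$ is bounded in $\Psi^k$ and has the same principal symbol as $L$. If $|\partial^jf|\le C_j\nu$ for all $j$, then $Lf$ satisfies bounds of the same form.

*Proof.* Let $l$ be the symbol of $L$. Consider any amplitude $\alpha(x,x')l(x,\xi)$ such that all derivatives of $\alpha$ are $O(\langle x-x'\rangle^n)$. Integration by parts in $\xi$ replaces it by
$$\alpha(x,x')\langle x-x'\rangle^{-2n}(1-\partial_\xi^2)^nl(x,\xi),$$
which is a standard classical amplitude of order $k$. Take $\alpha=\nu(x)/\nu(x')$. The last assertion follows because $\nu^{-1}L\nu$ is bounded on $C_b^\infty$. ∎

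## 3. The quasilinear structure

In this section $s\ge30$ is even. Put
$$P_2=(M^{-1}G_0)^s,\qquad P_1=M^{-1}P_2M,\qquad W=J^{-1}V.$$
These operators intertwine the linear equations exactly:
$$P_1M^{-2}G_0=M^{-2}G_0P_2,\qquad P_2M=MP_1.\tag{8}$$
The operators $\mathcal T^2+1$ and $[\mathcal T,f]$, for $f\in C_b^\infty$, are smoothing. So each $P_i$ is a differential operator with leading term $c\,\partial^s$, where $c=(-1)^{s/2}M^{-s}$, plus a smoothing operator. Both parts of $P_2$ have $\partial$ as a right factor.

A *coefficient* is a real-analytic function of $x$ and of the derivatives of $\eta,\psi_x,\mathcal G$ of order at most $s/2+2$, periodic in $x$. For a coefficient $e$, the map $U\mapsto e(U)-e(0)$ is analytic from $Z^{s-4}$ to $H^4$. Its differential at $0$ is a pseudodifferential operator applied to $U^\flat$.

For $j=0,1$, let $\mathcal N_j$ be the class of expressions $\mathcal M(U)U$ with
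$$\mathcal M:Z^{s-2}\to\mathcal L(Z^s,H^j)\quad\text{analytic}.$$
This class is stable under multiplication by coefficients and under $\Psi^0$. It contains every coefficient that vanishes at $U=0$. Operators in $\Psi^1$ map $\mathcal N_1$ to $\mathcal N_0$.

**Lemma 3.** Put $h=P_1\eta$ and $w=P_2\psi-Bh$. There are coefficients $e_0,e_1,e_2$ vanishing at $U=0$ such that
$$\begin{aligned}P_1\mathcal F_1&=-W\partial h+J^{-1}G_0w+R_1,\\ P_2\mathcal F_2-BP_1\mathcal F_1&=-W\partial w-(M+e_0)h+e_1w+e_2\mathcal Tw+R_2.\end{aligned}$$
Here $R_1\in\mathcal N_0$ and $R_2\in\mathcal N_1$, and neither has a linear part.

*Proof.* Let $w_k=\partial^k\psi-B\partial^k\eta$. Then
$$h-c\,\partial^s\eta\in\mathcal N_1,\qquad w-cw_s\in\mathcal N_1.\tag{9}$$

*Derivatives of $\mathcal G$.* Let $j\in\{0,1\}$ and $1\le k\le s-j$. By translation invariance, $\partial^k\mathcal G$ equals $D\mathcal G(U)[\partial^kU]$ plus a combination of terms
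$$D^n\mathcal G(U)[\partial^{k_1}U,\dots,\partial^{k_n}U],\qquad k_1\le k-1,\quad k_2,\dots,k_n\le s/2 .$$
These terms lie in $\mathcal N_j$ by (5). So (4) and Lemma 1 give
$$\partial^k\mathcal G=G_0w_k-V\partial^{k+1}\eta\mod\mathcal N_j.\tag{10}$$
In particular, $\partial^k\mathcal G\in\mathcal N_j$ when $k+j\le s-1$. Since $\partial w_{s-1}=w_s-B_x\partial^{s-1}\eta$, we also get
$$\partial^{s-1}\mathcal G=\mathcal Tw_s-V\partial^s\eta\mod\mathcal N_1.\tag{11}$$

*First identity.* In each Leibniz expansion below, at most one factor receives more than $s/2$ derivatives, and the other factors form a coefficient. Modulo $\mathcal N_0$,
$$P_1(J^{-1}\mathcal G)=cJ^{-1}\partial^s\mathcal G=J^{-1}G_0w-W\partial h.$$
Here we used (9), (10) and $[G_0,c]\in\Psi^0$.

*Second identity.* Let $\mathcal I$ consist of the sums $e_0h+e_1w+e_2\mathcal Tw+R$, with $R\in\mathcal N_1$ and with coefficients $e_i$ vanishing at $0$. By (9) and (11), $\mathcal I$ contains the product of any such coefficient with $\partial^s\eta$, $\partial^s\psi$ or $\partial^{s-1}\mathcal G$.

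As a function of $(\eta_x,\psi_x,\mathcal G)$, the quantity $N$ vanishes to second order and has gradient $(-BV,V,-B)$. Therefore, modulo $\mathcal I$,
$$\begin{aligned}P_2(J^{-1}N)+BP_1(J^{-1}\mathcal G)&=cJ^{-1}(\partial^sN+B\partial^s\mathcal G)\\&=cW(\partial^{s+1}\psi-B\partial^{s+1}\eta)=W\partial w .\end{aligned}$$
By (7), also $P_2Y=Mh$ modulo $\mathcal I$. This proves the second identity. The linear parts of $R_1$ and $R_2$ vanish by (8). ∎

**Lemma 4.** Let $U$ solve (1), and let $\partial_tU_a=\mathcal F(U_a)+r$. Assume that both are continuous in $Z^{s+9}$. Put $u=U-U_a$, and assume that $\|U_a\|_{s+5}+\|u\|_{s-2}$ is small. From now on, set
$$h=P_1u_1,\qquad w=P_2u_2-Bh,\qquad a=M+e_0+\partial_tB,$$
with all coefficients evaluated at $U$. Then
$$(\partial_t+W\partial)h-J^{-1}G_0w=f_1,\qquad(\partial_t+W\partial)w+ah=f_2,\tag{12}$$
where $f=(0,e_1w+e_2\mathcal Tw)+\mathcal Ku^\flat+\mathcal R$ and
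$$\|\mathcal R\|_{L^2\times H^1}\lesssim\big(\|U_a\|_{s+5}^2+\|u\|_{s-2}\big)\|u\|_s+\|r\|_{s+1}.$$
The operator $\mathcal K:H^s\times H^s\to L^2\times H^1$ has norm $O(\|U_a\|_{s+5})$. Moreover, $\mathcal Ku^\flat$ is a finite sum of terms
$$L_0\big((L_1U_a^\flat)(L_2u^\flat)\big),\tag{13}$$
with fixed classical pseudodifferential operators $L_i$.

*Proof.* Subtract the identities of Lemma 3 at $U$ and at $U_a$. This gives (12). Its source consists of $(0,e_1w+e_2\mathcal Tw)$, the residual terms $-(P_1r_1,P_2r_2-BP_1r_1)$, and a remainder $\widetilde R$.

The remainder has two kinds of terms. The first is
$$R(U)-R(U_a)=\mathcal M(U)u+\big(\mathcal M(U)-\mathcal M(U_a)\big)U_a.$$
The others contain a difference of coefficients $e(U)-e(U_a)$, with the high derivatives falling only on $U_a$. Examples are $(B(U)-B(U_a))P_1\mathcal F_1(U_a)$ and $W\partial\big((B(U)-B(U_a))P_1\eta_a\big)$.

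Write each difference as the integral of a derivative. This gives $\widetilde R=\widetilde{\mathcal M}(U_a,u)u$, where
$$\widetilde{\mathcal M}:Z^{s+5}\times Z^{s-2}\to\mathcal L(Z^s,L^2\times H^1)$$
is analytic and vanishes at $(0,0)$. Let $\mathcal K$ be its Taylor term linear in $U_a$. The bounds follow from Taylor's formula.

Finally, $\mathcal Ku^\flat$ is the part of $\widetilde R$ that is bilinear in $(U_a,u)$. For smooth functions, we may compute this part from the identities of Lemma 3. In them, every term other than $R_1,R_2$ has a quadratic part that is a sum of expressions $L_0((L_1U^\flat)(L_2U^\flat))$. So the same holds for $R_1,R_2$, and (13) follows. ∎

## 4. Stability on the KdV time scale

Define the energy norm by $\|u\|_*^2=\|u_1\|^2+(u_2,G_0u_2)$. The second term is comparable to $\|\partial u_2\|^2_{H^{-1/2}}$, so $\|u\|_0\lesssim\|u\|_*\lesssim\|u\|_1$.

**Proposition 5.** Let $\partial_tU_a=\mathcal F(U_a)+r$ on $[0,T_0\varepsilon^{-3}]$. Assume the following, uniformly in $t$ and $\varepsilon$.

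**(H1)** $\|U_a\|_k\le C_k\varepsilon^{3/2}$ for all $k$, and $\|r\|_{s+1}\le C\varepsilon^{13/2}$.

**(H2)** There is a bounded function $q(t,x)$ such that $m=\partial_tq$ is an admissible weight, $\varepsilon^3\lesssim m\lesssim\varepsilon^2$, and for all $j\ge0$,
$$|\partial^{j+1}q|+|\partial^jU_a^\flat|+\varepsilon^{-1}|\partial^j\partial_tU^\flat_a|\le C_jm .$$

Let $U$ be an $H^\infty$ solution of (1) on $[0,t_1]\subset[0,T_0\varepsilon^{-3}]$, and suppose that $u=U-U_a$ satisfies $\|u(0)\|_{s+1}\le C\varepsilon^{7/2}$. Then, for small $\varepsilon$,
$$\|u\|_*+\varepsilon^{1/2}\|u\|_s\le C'\varepsilon^{7/2}\quad\text{on }[0,t_1],\tag{14}$$
with $C'$ independent of $\varepsilon$ and $t_1$.

*Proof.* By continuity, we may assume that the left side of (14) is at most $\varepsilon^{7/2-1/s}$. Interpolation then gives
$$\|u\|_{s-2}\lesssim\varepsilon^3 .\tag{15}$$

**Step 1: weights and norms.** Let $K\ge1$ be a constant to be chosen. Put
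$$\rho=-Kq,\qquad\mu=m^{1/2},\qquad\omega=\mu e^\rho.$$
We have $|\partial^{j+1}\rho|\le C_jK\varepsilon^2$ and $|\rho(x)-\rho(x')|\le CK\min(1,\varepsilon^2|x-x'|)$. Consider separately $|x-x'|\le\varepsilon^{-1}$ and $|x-x'|\ge\varepsilon^{-1}$. This shows that, for $\varepsilon\le\varepsilon_0(K)$, the weights $e^\rho$ and $\omega$ are admissible **with constants independent of $K$**. Until $K$ is fixed, only constants written $C_K$ depend on it.

Define
$$\mathcal D=\|\omega h\|^2+\|\omega w\|_{H^{1/2}}^2,\qquad \mathcal Q=\|h\|^2+\|w\|_{H^{1/2}}^2+\|u\|_*^2.$$
The map $u^\flat\mapsto(P_1u_1,P_2u_2)=(h,w+Bh)$ is elliptic of order $s$, and $\|B\|_{L^\infty}\le\varepsilon$. So for admissible $\nu$ and any $\delta>0$, Lemma 2 gives
$$\|\nu u^\flat\|_{H^s}\lesssim\|\nu h\|+\|\nu w\|+\|\nu u^\flat\|,\tag{16}$$
$$\|\nu w\|\le\delta\|\nu w\|_{H^{1/2}}+C_\delta\big(\|\nu u^\flat\|+\varepsilon\|\nu h\|\big).\tag{17}$$
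For (17), interpolate between $H^{1/2}$ and $H^{-s}$.

Let $e$ be any of $W$, $e_1$, $e_2$, $\partial_t(aJ)$, $\partial(aJW)$. Use (1) to eliminate time derivatives. Then $e$ is an analytic map $Z^{s-2}\to H^3$, it vanishes at $0$, and its differential at $0$ is pseudodifferential. Put $e^{\rm loc}=De(0)U_a$. By (H1), (H2), (15) and Lemma 2,
$$e=e^{\rm loc}+e^{\rm sm},\qquad|\partial^je^{\rm loc}|\le C_jm,\qquad\|e^{\rm sm}\|_{H^3}\le C\varepsilon^3.\tag{18}$$

**Step 2: the source.** Write $f=f^{\rm loc}+f^{\rm sm}$, where
$$f^{\rm loc}=\mathcal Ku^\flat+(0,e_1^{\rm loc}w+e_2^{\rm loc}\mathcal Tw).$$
By (13), the operator $\omega m^{-1}\mathcal K\omega^{-1}$ is a sum of products
$$(\omega m^{-1}L_0m\omega^{-1})\,(m^{-1}L_1U_a^\flat)\,(\omega L_2\omega^{-1}).$$
The middle factor is multiplication by a function bounded in $C_b^\infty$. So these operators form a bounded family in some $\Psi^n$.

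For fixed $\varepsilon$, the weights preserve Sobolev spaces. Each member of the family therefore maps $H^s\times H^s$ to $L^2\times H^1$. Hence its homogeneous symbols of degree greater than $s$ in the first row, and greater than $s-1$ in the second row, vanish. The two rows are thus bounded families in $\Psi^s$ and $\Psi^{s-1}$.

With (16), (18) and Lemma 4, we obtain
$$\begin{aligned}\|\mu^{-1}e^\rho f^{\rm loc}\|_{L^2\times H^{1/2}}&\le C\big(\mathcal D^{1/2}+\|\omega u^\flat\|\big),\\ \|f^{\rm sm}\|_{L^2\times H^{1/2}}&\le C\big(\varepsilon^3\mathcal Q^{1/2}+\varepsilon^{13/2}\big).\end{aligned}\tag{19}$$

**Step 3: the high-order energy.** Put $\tilde h=e^\rho h$, $\tilde w=e^\rho w$ and $\mathcal C=e^\rho G_0e^{-\rho}-G_0$. Define
$$E=(aJ\tilde h,\tilde h)+(\tilde w,G_0\tilde w).$$
Here $aJ=M^3+o(1)$ is bounded below. By (12) and $\rho_t=-Km$,
$$\begin{aligned}\tfrac12E'={}&-K(aJm\tilde h,\tilde h)-K(m\tilde w,G_0\tilde w)\\&+\tfrac12\big((\partial_t(aJ)+\partial(aJW))\tilde h,\tilde h\big)-(W\partial\tilde w,G_0\tilde w)\\&+(a\tilde h,\mathcal C\tilde w)\\&+(aJ\tilde h,e^\rho f_1+W\rho_x\tilde h)+(G_0\tilde w,e^\rho f_2+W\rho_x\tilde w).\end{aligned}$$
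We estimate the four lines in turn.

*First line.* The operators $\mu G_0\mu^{-1}-G_0$ are bounded in $\Psi^0$. So this line is at most $-c_0K\mathcal D+C_K\|\omega w\|^2$, with $c_0>0$ independent of $K$.

*Second line.* By (18), its first term is at most $C\mathcal D+C_K\varepsilon^3\mathcal Q$. For the other term, write
$$2(W\partial\tilde w,G_0\tilde w)=(\mathcal L_W\tilde w,\tilde w),\qquad\mathcal L_W=G_0W\partial-\partial WG_0 .$$
The operators $\mu^{-1}\mathcal L_{W^{\rm loc}}\mu^{-1}$ are bounded in $\Psi^2$, and their symbols of order two vanish. So $W^{\rm loc}$ contributes at most $C\mathcal D$. Next, the inequality
$$|\xi'g(\xi)-\xi g(\xi')|\lesssim|\xi-\xi'|\min(|\xi|,|\xi'|)$$
gives, for any function $\varphi$,
$$|(\mathcal L_\varphi\tilde w,\tilde w)|\lesssim\|\varphi\|_{H^2}\|\tilde w\|_{H^{1/2}}^2.\tag{20}$$
So $W^{\rm sm}$ contributes at most $C_K\varepsilon^3\mathcal Q$.

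*Third line.* Write $e^{\rho(x)-\rho(x')}-1=(x-x')\mu(x)\mu(x')\alpha(x,x')$. By (H2), all derivatives of $\alpha$ are $O_K(\langle x-x'\rangle^n)$ for some fixed $n$. After one integration by parts, $\mu^{-1}\mathcal C\mu^{-1}$ has amplitude $i\alpha g'(\xi)$, which has order zero. By the proof of Lemma 2, this line is at most
$$C_K\|\omega h\|\,\|\omega w\|\le\mathcal D+C_K\|\omega w\|^2.$$

*Fourth line.* Use (19), together with $\|\mu G_0\tilde w\|_{H^{-1/2}}\le C\mathcal D^{1/2}$ and $\|W\rho_x\|_{H^2}\le C_K\varepsilon^3$. This line is at most
$$C\mathcal D+C\|\omega u^\flat\|^2+C_K\big(\varepsilon^3\mathcal Q+\varepsilon^{13/2}\mathcal Q^{1/2}\big).$$

For small $\varepsilon$, (17) gives $C_K\|\omega w\|^2\le\mathcal D+C_K'\|\omega u^\flat\|^2$. Also $\|\omega u^\flat\|^2\le C_K\varepsilon^2\|u\|_*^2$. All the positive multiples of $\mathcal D$ above are independent of $K$. We now fix $K$ large and obtain
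$$E'+\mathcal D\le C\big(\varepsilon^2\|u\|_*^2+\varepsilon^3\mathcal Q+\varepsilon^{13/2}\mathcal Q^{1/2}\big).\tag{21}$$
By (16) and (17), $\|u\|_s^2\lesssim\mathcal Q\simeq E+\|u\|_*^2$.

**Step 4: the low-order energy.** By (6) and (7), the linear and quadratic parts of $\mathcal F$ add up to $M^{-2}(\delta_\psi\mathcal H,-\delta_\eta\mathcal H)$, where
$$\mathcal H=\tfrac12\int M^3\eta^2+\tfrac12(\psi,G_0\psi)+\tfrac12\int\eta\big(\psi_x^2-(G_0\psi)^2\big).$$
Let $H=\frac12D^2\mathcal H(U_a)[u,u]$. Explicitly,
$$H=\tfrac12\int M^3u_1^2+\tfrac12(u_2,G_0u_2)+H_3(U_a;u),$$
$$H_3(U_a;u)=\tfrac12\int\eta_a\big((\partial u_2)^2-(G_0u_2)^2\big)+\int u_1\big(\partial\psi_a\,\partial u_2-G_0\psi_a\,G_0u_2\big).$$
Then $u_t=M^{-2}(\delta_{u_2}H,-\delta_{u_1}H)+\mathcal S$, with
$$\|\mathcal S\|_1\lesssim\|u\|_5^2+\varepsilon^4\|u\|_5+\varepsilon^{13/2}.\tag{22}$$
To see this, consider the terms of $\mathcal S$ that are linear in $u$. The cubic Taylor term of $\mathcal F$ contains at most three derivatives, and $U_a^\flat=O(\varepsilon^2)$ in $C_b^\infty$. It therefore contributes $O(\varepsilon^4\|u\|_5)$. By analyticity, the higher terms contribute $O(\|U_a\|_5^3\|u\|_5)=O(\varepsilon^{9/2}\|u\|_5)$.

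The Hamiltonian part of $u_t$ cancels in $H'$, so
$$H'=H_3(\partial_tU_a;u)+D_uH[\mathcal S].$$
By (H2), Lemma 2 and (16),
$$|H_3(\partial_tU_a;u)|\lesssim\varepsilon\|\mu u^\flat\|_{H^1}^2\lesssim\varepsilon\mathcal D+\varepsilon^3\|u\|_*^2 .$$
Therefore
$$H'\le C_1\varepsilon\mathcal D+C\varepsilon^3\|u\|_*^2+C\big(\|u\|_*+\varepsilon^2\|u\|_1\big)\|\mathcal S\|_1.\tag{23}$$

**Step 5: the combination.** Put $\mathcal E=H+C_1\varepsilon E$. Since $|H_3(U_a;u)|\lesssim\varepsilon^2\mathcal Q$, we have
$$\mathcal E\simeq\|u\|_*^2+\varepsilon\mathcal Q .$$
Interpolation and the bootstrap assumption give $\|u\|_5\lesssim\varepsilon^{-5/(2s)}\mathcal E^{1/2}$ and $\|u\|_5^2\lesssim\varepsilon^{7/2-6/s}\mathcal E^{1/2}$. So (22) yields $\|\mathcal S\|_1\lesssim\varepsilon^3\mathcal E^{1/2}+\varepsilon^{13/2}$.

Add $C_1\varepsilon$ times (21) to (23). The terms in $\mathcal D$ cancel, leaving
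$$\mathcal E'\le C\varepsilon^3\mathcal E+C\varepsilon^{13/2}\mathcal E^{1/2}.$$
Since $\mathcal E(0)\lesssim\varepsilon^7$, Gronwall's inequality gives $\mathcal E\lesssim\varepsilon^7$ for $t\le T_0\varepsilon^{-3}$. This proves (14) and, for small $\varepsilon$, improves the bootstrap assumption. ∎

## 5. The approximate solution

Put $\tau=\varepsilon t$ and $X=\varepsilon x$. As in [5], we pass through a Boussinesq system:
$$v_\tau+p_X=0,\qquad(1-\varepsilon^2\sigma\partial_X^2)p_\tau+v_X+\varepsilon^2b\,(pv_X+2vp_X)=0,\tag{24}$$
with data $(p_0,v_0)$. Write $p_\pm=(p\pm v)/2$.

**Lemma 6.** For small $\varepsilon$, the solution of (24) exists for $0\le\tau\le T_0\varepsilon^{-2}$. For every $k$,
$$\|p_\pm-A_\pm(\varepsilon^2\tau,X\mp\tau)\|_{H^k_X}\le C_k\varepsilon.$$
All $\tau$-derivatives of $p$ and $v$ are uniformly bounded in every $H^k_X$.

*Proof.* Evaluate $A_\pm$ at $(T,X\mp\tau)$, and put $\Theta_\pm=\sigma A_\pm'''+3bA_\pm A_\pm'$. When $p_\pm=A_\pm$, the expression $\sigma v_{XXX}+b(pv_X+2vp_X)$ equals
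$$\Theta=\Theta_+-\Theta_-+b(A_+A_-'-A_-A_+').$$
With $T$ as a parameter, solve
$$(\partial_\tau\pm\partial_X)\tilde A_\pm=-\tfrac12(\Theta\mp\Theta_\pm),\qquad\tilde A_\pm|_{\tau=0}=0 .$$
Along a characteristic, every source term is an exact derivative except the multiple of $A_\pm'A_\mp$. That term produces $A_\pm'$ times an integral of $A_\mp$ over an interval of length $2\tau$. Hence $\tilde A_\pm$ and $\partial_T\tilde A_\pm$ are $O(1+\sqrt\tau)=O(\varepsilon^{-1})$ in every $H^k$.

Define $(p^*,v^*)$ by $p^*_\pm=A_\pm+\varepsilon^2\tilde A_\pm$ at $T=\varepsilon^2\tau$. By (2),
$$(\partial_\tau\pm\partial_X)p_\pm^*=-\tfrac12\varepsilon^2\Theta+O(\varepsilon^3).$$
So $(p^*,v^*)$ solves (24) up to $O(\varepsilon^3)$ in every $H^k$, with the same data.

For fixed $\varepsilon$, (24) is an ordinary differential equation for $(p,v)\in H^{k+1}\times H^k$. Put $(\dot p,\dot v)=(p-p^*,v-v^*)$. For $k\ge2$, define
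$$I_k=\sum_{j\le k}\int(\partial_X^j\dot p)^2+\varepsilon^2\sigma(\partial_X^{j+1}\dot p)^2+(1+\varepsilon^2bp)(\partial_X^j\dot v)^2 .$$
As long as $I_2\le1$, the functions $p,v,p_X,v_X,p_\tau$ are bounded. Integration by parts and Moser's commutator estimate then give
$$\partial_\tau I_k\le C_k\big(\varepsilon^2I_k+\varepsilon^3I_k^{1/2}\big).$$
Thus $I_k\le C_k'\varepsilon^2$, first for $k=2$ by continuity, and then for all $k$. The bounds on $\tau$-derivatives follow from (24). ∎

A *profile* is a finite sum of terms $f(\tau,X)\theta(x)$. Here $\theta$ is smooth and $\ell$-periodic, and all $\tau$-derivatives of $f$ are uniformly bounded in every $H^k_X$. We write $\mathcal O(\varepsilon^n)$ for a function of $x$ that is $O(\varepsilon^{n-1/2})$ in every $H^k$.

At $X=\varepsilon x$, a profile is $\mathcal O(1)$ and is bounded in $C_b^\infty$. Expanding $\theta$ in a Fourier series and applying Taylor's formula to $g$ gives
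$$G_0(f\theta)=\sum_{j<n}\frac{\varepsilon^j}{j!}(D_X^jf)\,\big(g^{(j)}(D)\theta\big)+\mathcal O(\varepsilon^n).\tag{25}$$
The analogous expansion holds for $\mathcal T$.

**Lemma 7.** Let $\Phi_X=v$ and $\Phi_\tau=-p$. There are profiles $\eta_j,\psi_j$, with $\psi_3=\chi p_\tau$, such that
$$\eta_a=\varepsilon^2M^{-1}p+\sum_{j=4}^6\varepsilon^j\eta_j,\qquad\psi_a=\varepsilon\Phi+\sum_{j=3}^6\varepsilon^j\psi_j$$
solves (1) up to $\mathcal O(\varepsilon^7)$. In particular, (H1) holds.

*Proof.* The expansions of $\eta_a$ and $\partial\psi_a$ start at order $\varepsilon^2$. Those of $G_0\psi_a$, $\partial^2\psi_a$ and $B(U_a)$ start at order $\varepsilon^3$. By (6), $G_2(\eta_a)\psi_a=\mathcal O(\varepsilon^7)$. The quartic Taylor terms are $\mathcal O(\varepsilon^8)$. By analyticity, the remaining terms are $O(\varepsilon^{15/2})$ in $H^k$. It therefore suffices to solve, modulo $\mathcal O(\varepsilon^7)$,
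$$M^2\partial_t\eta_a-G_0\psi_a+\partial(\eta_a\partial\psi_a)+G_0(\eta_aG_0\psi_a)=0,\tag{26}$$
$$\partial_t\psi_a+Y+M^{-2}N=0 .\tag{27}$$

Equation (27) holds at orders $\varepsilon^2$ and $\varepsilon^3$. At order $\varepsilon^j$, for $j=4,5,6$, it determines $M\eta_j$ from profiles of lower index. In particular,
$$M\eta_4=-\partial_\tau\psi_3-\tfrac12M^{-2}v^2,\qquad M\eta_5=-\partial_\tau\psi_4-M^{-2}v\,\partial_x\psi_3 .$$

By (25), the coefficient of $\varepsilon^j$ in (26) is $f_j-G_0\psi_j$, for $3\le j\le6$. Here $G_0$ acts on the periodic variable, and $f_j$ involves only profiles of lower index. Define $\psi_j$ by
$$G_0\psi_j=f_j-\overline{f_j},\qquad\overline{\psi_j}=0 .$$
This determines all the profiles recursively. It remains to show that $\sum_{j=3}^6\varepsilon^j\overline{f_j}=\mathcal O(\varepsilon^7)$.

We have
$$f_3=Mp_\tau+v_X,\qquad f_4=-g'(D)D_X\psi_3+(M^{-1})'pv.$$
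Thus $\psi_3=\chi p_\tau$, $\overline{f_3}=p_\tau+v_X$ and $\overline{f_4}=0$.

The expansions of the terms $G_0\psi_j$ have zero mean. Since $g(0)=g'(0)=0$, the last term of (26) has zero mean up to and including order $\varepsilon^6$. Put $\gamma=\overline{\chi'/M}$. Then
$$\overline{f_5}=\partial_\tau\overline{M^2\eta_4}+\tfrac13v_{XXX}+b(pv)_X,\qquad\overline{f_6}=\partial_\tau\overline{M^2\eta_5}+\gamma(pp_\tau)_X .$$

*Order five.* We have $\overline{M^2\eta_4}=-\overline{M\chi}\,p_{\tau\tau}-\frac b2v^2$. By (24), $v_\tau=-p_X$, $v_X=-p_\tau+\mathcal O(\varepsilon^2)$ and $p_{\tau\tau}=p_{XX}+\mathcal O(\varepsilon^2)$, and these relations may be differentiated in $\tau$ and $X$. Hence
$$\overline{f_5}=-\sigma p_{\tau XX}+b(pv_X+2vp_X)+\mathcal O(\varepsilon^2).$$
By (24), $\varepsilon^3\overline{f_3}+\varepsilon^5\overline{f_5}=\mathcal O(\varepsilon^7)$.

*Order six.* Since $g'$ is odd and $\chi$ is real, $\overline{\chi\,g'(D)\chi}=0$. By the symmetry of $G_0$,
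$$\overline{M\psi_4}=\overline{\chi\,G_0\psi_4}=\overline{\chi f_4}=-\gamma pv .$$
Therefore
$$\overline{M^2\eta_5}=\gamma(pv)_\tau-\gamma vp_\tau=-\gamma pp_X.$$
It follows that $\overline{f_6}=\gamma\big((pp_\tau)_X-(pp_X)_\tau\big)=0$. ∎

**Lemma 8.** The function $U_a$ of Lemma 7 satisfies (H2).

*Proof.* Define
$$k_\pm=\langle X\rangle^{-2}*\sum_{j\le2}(\partial_X^jp_\pm)^2,\qquad\beta_\pm=(k_\pm+\varepsilon^2)^{1/2}.$$
The weights $\beta_\pm$ are admissible in $X$, because $\langle X\rangle^{-2}$ is. Also $\|k_\pm\|_{L^1}\lesssim1$. The local Sobolev inequality and the definition give
$$\varepsilon+|p_\pm|+|\partial_Xp_\pm|\lesssim\beta_\pm\lesssim1,\qquad0\le\varepsilon(\beta_\pm-\varepsilon)\le k_\pm/2 .$$

By (24), $(\partial_\tau\pm\partial_X)p_\pm=O(\varepsilon^2)$ in every $H^k_X$. Hence $(\partial_\tau\pm\partial_X)k_\pm=\varepsilon^2l_\pm$, with $l_\pm$ bounded in every $W^{j,1}$. Put
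$$q=\varepsilon\int_X^\infty(\beta_+-\varepsilon)\,dX'+\varepsilon\int_{-\infty}^X(\beta_--\varepsilon)\,dX'+(2+\Lambda)\varepsilon^3t,$$
where $\Lambda$ is a constant. Then $q$ is bounded, and
$$\partial_xq=\varepsilon^2(\beta_--\beta_+),\qquad m=\partial_tq=\varepsilon^2(\beta_++\beta_-)+\varepsilon^3(\Lambda+\vartheta),$$
where
$$\vartheta=\int_X^\infty\frac{\varepsilon l_+}{2\beta_+}\,dX'+\int_{-\infty}^X\frac{\varepsilon l_-}{2\beta_-}\,dX' .$$
Since $\beta_\pm\ge\varepsilon$, the function $\vartheta$ and all its $X$-derivatives are uniformly bounded. Choose $\Lambda\ge\sup|\vartheta|$. Then $m\simeq\varepsilon^2(\beta_++\beta_-)$ is admissible, $\varepsilon^3\lesssim m\lesssim\varepsilon^2$, and $|\partial^{j+1}q|\le C_jm$.

Finally, with remainders measured in $C_b^\infty$,
$$(\eta_a,\partial\psi_a)=\varepsilon^2(p/M,v)+O(\varepsilon^3),\qquad\partial_t(\eta_a,\partial\psi_a)=-\varepsilon^3(v_X/M,p_X)+O(\varepsilon^4).$$
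An $x$-derivative falling on a function of $X$ gains a factor $\varepsilon$. So all $x$-derivatives of these two quantities are $O(m)$ and $O(\varepsilon m)$, respectively. Lemma 2 transfers the bounds to $U_a^\flat$ and $\partial_tU_a^\flat$. ∎

## 6. Proof of the Theorem

We use the local existence theorem for arbitrary bottoms of Alazard, Burq and Zuily [1], with the continuation criterion of de Poyferré [18, Theorem 1.4]. Together they imply the following statement in physical variables.

> Suppose that the initial elevation and surface potential are in $H^\infty$, and that the distance from the surface to the bottom and the Taylor coefficient have positive lower bounds. Then there is a unique local $H^\infty$ solution. It continues as long as these two quantities stay bounded below and the elevation, surface potential and surface velocity stay bounded in $H^4$.

Since $p_\tau=-v_X+\mathcal O(\varepsilon^2)$, assumption (3) gives $\|U(0)-U_a(0)\|_{s+1}\lesssim\varepsilon^{7/2}$.

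**Smooth data.** Suppose first that $\eta_0,\psi_0\in H^\infty$. While $\|U\|_s$ is small, the map $x\mapsto x_1=\operatorname{Re}F(x+i\eta)$ is a diffeomorphism, and the physical and conformal formulations are equivalent.

Proposition 5 and Lemmas 7 and 8 give (14), and hence $\|U\|_s\lesssim\varepsilon^{3/2}$, as long as the solution exists and $t\le T_0\varepsilon^{-3}$. The surface thus stays away from the bottom. The Taylor coefficient is $1$ plus the vertical acceleration at the surface, so it is $1+O(\varepsilon^{3/2})$. By (1), $\|\psi\|_{L^2}$ grows at most linearly in time. The solution therefore continues up to $T_0\varepsilon^{-3}$.

**General data and uniqueness.** Let $U,U'$ be two solutions that are small in $C_tZ^{s-1}$. Apply Lemma 4 with index $s'=s-10\ge30$, with $U_a=U'$ and $r=0$. Use the energy of Step 3 with $\rho=0$.

Lemma 4 and (20) give $E'\lesssim\mathcal Q$. Since $\mathcal F$ is Lipschitz from $Z^3$ to $Z^1$, also $(\|u\|_*^2)'\lesssim\mathcal Q$. As $\mathcal Q\simeq E+\|u\|_*^2$, we get
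$$\|(U-U')(t)\|_{s'}\le Ce^{Ct}\|(U-U')(0)\|_{s'+1}.\tag{28}$$
With a continuity argument, this proves uniqueness.

The space $H^\infty\times H^\infty$ is dense in $Z^{s+1}$. For fixed $\varepsilon$, approximate the data by such smooth data. The corresponding solutions satisfy (14) uniformly. By (28) and interpolation, they converge in $C([0,T_0\varepsilon^{-3}];Z^{s-1})$ to a solution. It satisfies (14) by weak lower semicontinuity.

**Error bounds.** By (14), $\|U-U_a\|_s\lesssim\varepsilon^3$. By Lemmas 6 and 7,
$$(\eta_a,\partial\psi_a)-\varepsilon^2\big(M^{-1}(A^\varepsilon_++A^\varepsilon_-),\,A^\varepsilon_+-A^\varepsilon_-\big)$$
is $O(\varepsilon^{5/2})$ in every $H^k$ and $O(\varepsilon^3)$ in $L^\infty$. This proves the first estimate of the Theorem.

By (7),
$$\zeta(t,x_1)=Y=M\eta+O(\eta^3)=\varepsilon^2(A^\varepsilon_++A^\varepsilon_-)(t,x)+O(\varepsilon^3).$$
Since $F(z)-z$ is periodic, $|x_1-x|\le C$. Replacing $x$ by $x_1$ on the right therefore costs $O(\varepsilon^3)$. This proves the second estimate. ∎
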